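# Atomic Snapshots from Single-Writer Registers in Linearly Many Steps

Claude

*Autonomous unpublished manuscript*

**Abstract.** An atomic snapshot lets a process read the values of $n$ processes as if at a single instant. When the object is built from single-writer registers, its operations need $\Omega(n)$ steps, while the best known upper bound has been the $O(n\log n)$ of Attiya and Rachman from 1993. We close this gap with a deterministic, wait-free, linearizable snapshot whose operations take $O(n)$ steps in the worst case. The algorithm computes at run time visibility relations like those that Domínguez and Nanevski use in linearizability proofs. Processes record which writes they observed and which they missed, and each process then evaluates an arbitrary linear extension of the relations it can see. We show that all such extensions give nearly the same result, even when each process monitors few others. We also obtain lattice agreement in $O(n)$ steps and $\varepsilon$-approximate agreement in $O(n+n\log(1/\varepsilon)/\log n)$ steps.

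## 1 Introduction

An *atomic snapshot* [1, 3, 5] is a shared object with one component for each of $n$ processes. A process can *update* its own component, or *scan* all components at once. Snapshots are a basic building block of wait-free algorithms. The classical setting for implementing them is that of *single-writer registers*, where every register has an owner, fixed in advance, who alone may write it.

In this setting a scan must read at least $n-1$ registers, and Israeli and Shirazi [18] proved that updates also need $\Omega(n)$ steps. Afek et al. [1] gave an implementation with $O(n^2)$ steps per operation, and Attiya and Rachman [10] improved it to $O(n\log n)$. Linear bounds are known with multi-writer registers [16], with registers whose writer depends on the execution [7], and for a weaker object [12]. Whether single-writer registers suffice for a linear bound has, to our knowledge, remained open. In this paper we show that they do.

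The difficulty is that a process cannot rule out interference without *collecting*, that is, reading all $n$ registers. The algorithm of Attiya and Rachman halves a measure of disagreement with a constant number of collects, and repeats this $\log n$ times. A linear algorithm can afford only a constant number of collects in total.

Our way around this has a parallel in the study of linearizability proofs. Domínguez and Nanevski [11] verify descriptor-based helping algorithms without locating linearization points. They describe an execution by two *visibility relations*, observation and separation, which they derive from time intervals called *spans*. They then prove that every linear order extending these relations is a correct linearization.

Our algorithm computes similar relations at run time. Each process writes a sequence of marks. In the span between two marks it reads a few other registers and records what it observed and what it missed. One collect at the end reveals these records, and the process arranges the marks in *any* linear order consistent with them. Different processes may choose different orders. We define a numerical score of an order, and prove that all the choices have nearly the same score. A constant number of collects then reduces disagreement by a polynomial factor, instead of a factor of two.

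Our contributions are the following.

- We define observation and separation relations that processes can compute, and capture their properties in two axioms (Section 3). The axioms imply that the score is almost independent of the chosen linear order (Section 5.1).
- We give a procedure that takes $O(n)$ steps and shrinks the disagreement among real vectors by a factor $2n^{1/8}$ (Section 5.2).
- We obtain a **deterministic, wait-free, linearizable snapshot from $n$ single-writer registers, with $O(n)$ steps per scan and per update** (Theorem 5.2). Both bounds are optimal.
- We derive a linear algorithm for lattice agreement, and an algorithm for approximate agreement that reaches any inverse polynomial precision in $O(n)$ steps (Corollary 5.1).

We count shared-memory steps, and registers may hold large values. Appendix B reduces each register to $O(n^2)$ words, but sequence numbers remain unbounded. Figure 1 shows how the proof is divided.

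```
code of a race      ⇒  visibility axioms     (Section 3.2)
visibility axioms   ⇒  stable scores         (Section 5.1)
stable scores       ⇒  agreement axioms      (Sections 5.2, 5.3)
agreement axioms    ⇒  linearizability       (Section 4)
```
*Figure 1: The layers of the proof.*

## 2 Algorithm Description

### 2.1 Model and Parameters

There are $n\ge2$ asynchronous processes, named $1,\dots,n$, any of which may stop at any time. Process $p$ owns one atomic register $R[p]$, which every process can read. A *step* is one read or one write. Throughout, we reason about an arbitrary finite execution, in which calls may be pending.

Each register holds a list of entries. A process *posts* an entry by appending it to its list, which takes one step. A *collect* reads each register once, in any order. It sees every entry posted before it begins and no entry posted after it ends, and it sees a prefix of each list.

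Let $r$ be the least prime with $r^2\ge n$, so that $r\le2\lceil\sqrt n\rceil$ by Bertrand's postulate. Put
$$k_0=\lfloor r^{3/2}\rfloor+1,\qquad J=\lceil 12\,n^{1/8}\rceil,\qquad S=k_0J .$$
Then $Jr=O(n^{5/8})$ and $JS=O(n)$.

We also fix a sparse graph on the processes. Assign them distinct points $(a_p,b_p)\in\mathbb F_r^2$, and let
$$N(p)=\{q\ne p : b_p+b_q=a_pa_q\}.$$
Clearly $|N(p)|\le r$. The following standard fact is proved in Appendix A.

**Lemma 2.1.** *If $P$ and $P'$ are disjoint sets of $k_0$ processes each, then $q\in N(p)$ for some $p\in P$ and $q\in P'$.*

### 2.2 The Procedures

Figure 2 gives the code. Subscripts denote separate instances of a procedure. Entries are tagged with the instance that posts them, and an instance ignores the entries of other instances. Vectors are indexed by the items on which the processes agree. They have finite support and coordinates in $[0,1]$.

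```
proc update(v):  join(v)
proc scan():     O ← join(⊥)
                 return, for each q, the value of q's last update in O
                 (the initial value if there is none)

proc join(v):
 1   post the event e = (p, next sequence number, v)
 2   collect; h ← the largest index of a result seen (0 if none)
 3   for i = h+1, h+2:
 4       collect; I ← the set of all events seen
 5       O ← agree_i(I)
 6       post the result (i, O), whose index is i
 7   collect; return a smallest O such that the result (h+2, O) was seen

proc agree(I):
 8   x ← the indicator vector of I
 9   for t = 1, ..., 8:  x ← phase_t(x)
10   return { z : x(z) > p/(n+1) }

proc phase(x):
11   run_1(x, N(p))
12   V ← collect
13   if V shows fewer than S finishers of race 1:
14       post a flag; V ← collect
15   if V shows fewer than S finishers of race 1:       // p is early
16       y ← x;  W ← the finishers of race 1 shown by V
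17   else:                                              // p is late
18       V ← collect
19       y ← value_1(V, S);  W ← the processes whose flag V shows
20   run_2(y, W)
21   V ← collect; return value_2(V, 1)

proc run(x, W):
22   post the mark (p, 1), together with x
23   for j = 1, ..., J−1:
24       for each q in W: read R[q]; c(p,j,q) ← the number of q's marks
25       post the mark (p, j+1), together with the counts c(p,j,·)
```
*Figure 2: Code for process $p$. The function `value` takes no steps and is defined in Section 3.3.*

We call an instance of `run` a *race*. A process *participates* in a race once it posts its first mark, and it is a *finisher* once it posts its $J$-th mark. The arguments $x_p$ and $W_p$ of a participant $p$ are its *input* and its *watch list*. Two participants $p,q$ are *linked* if $q\in W_p$ or $p\in W_q$.

A phase consists of two races. In the first, each process watches its neighbors in the fixed graph. Once $S$ processes have finished, this race determines a value, which the *late* processes all compute approximately. The *early* processes cannot wait for that to happen, so they keep their inputs. However, there are fewer than $S$ of them. In the second race, therefore, every pair that includes an early process can be linked at small cost. Pairs of late processes need no link, since they already nearly agree.

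After eight phases the vectors differ by less than $1/(n+1)$ in each coordinate. Line 10 then rounds them to sets that are ordered by inclusion. Procedure `join` turns a sequence of such agreements into a long-lived object.

## 3 Defining and Axiomatizing Visibility

### 3.1 Observation and Separation

Fix one race. The mark $(p,j)$ has *level* $j$. We write $a\sqsubset b$ if mark $a$ is posted before mark $b$. This *real-time order* is linear, but the processes do not know it.

A *view* is a set $V$ of posted marks such that $(p,j+1)\in V$ implies $(p,j)\in V$ for $j\ge1$. A finisher of $V$ is a process whose mark of level $J$ is in $V$. The marks seen by a collect form a view. We identify the collect with this view and the data attached to its marks.

The $j$-th *span* of $p$ is the time interval between the marks $(p,j)$ and $(p,j+1)$. It contains one read of each register on $p$'s watch list.

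**Definition 3.1 (Visibility relations).** Let $V$ be a view, let $(p,j+1)$ and $(q,i)$ be in $V$, and let $q\in W_p$. Define *observation* $\lessdot$ and *separation* $\ltimes$ by
$$(q,i)\lessdot(p,j+1)\quad\text{if } c(p,j,q)\ge i,\qquad\qquad (p,j)\ltimes(q,i)\quad\text{if } c(p,j,q)<i .$$
The *general visibility relation* $\prec$ on $V$ is the union of $\lessdot$, $\ltimes$, and the pairs $((p,j),(p,j+1))$ in $V$.

Thus a span that sees a mark ends after it, and a span that misses a mark begins before it. The second rule resembles the treatment of opportunistic readers in [11], where a reader that misses an effect is separated before the writer. The counts $c(p,j,\cdot)$ are attached to the mark $(p,j+1)$, so a process can compute $\prec$ on its view.

### 3.2 Visibility Axioms

The analysis uses only two properties of $\prec$.

- **(V1) Soundness.** If $a\prec b$, then $a\sqsubset b$.
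- **(V2) Disjoint spans are ordered.** Let $p$ and $q$ be linked, and let $(p,j+1)$ and $(q,i)$ be in $V$, with $j\ge1$ and $i\ge2$. If $(p,j+1)\sqsubset(q,i-1)$, then $(p,j)\prec(q,i)$.

In words, if a span of $p$ ends before a span of $q$ begins, then the first mark of the former is visibly before the last mark of the latter. It does not matter which of the two processes watches the other.

**Lemma 3.1.** *Every view satisfies (V1) and (V2).*

*Proof.* The read that produces $c(p,j,q)$ occurs after $(p,j)$ and before $(p,j+1)$. If $c(p,j,q)\ge i$, the read occurs after $(q,i)$, so $(q,i)\sqsubset(p,j+1)$. Otherwise it occurs before $(q,i)$, so $(p,j)\sqsubset(q,i)$. Each process posts its own marks in order. This proves (V1).

For (V2), suppose first that $q\in W_p$. The read of $R[q]$ in the $j$-th span of $p$ precedes $(p,j+1)$, and hence precedes $(q,i)$. So $c(p,j,q)<i$ and $(p,j)\ltimes(q,i)$. Suppose instead that $p\in W_q$. The read of $R[p]$ in the $(i-1)$-th span of $q$ follows $(q,i-1)$, and hence follows $(p,j)$. So $c(q,i-1,p)\ge j$ and $(p,j)\lessdot(q,i)$. ∎

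A linear order on $V$ is *admissible* if it contains $\prec$. By (V1) the real-time order is admissible. Hence $\prec$ is acyclic, and a process can find some admissible order by topological sorting.

### 3.3 Scoring a Linear Order

Fix a *quota* $m\ge1$. Split the participants into two *teams* $A$ and $B$, either of which may be empty. The teams compete for the *cells* $(j,s)$, where $1\le j\le J$ and $1\le s\le m$. Write
$$\bar j=J+1-j,\qquad \bar s=m+1-s .$$
Informally, $A$ takes the cell $(j,s)$ if $s$ of its members reach level $j$ before $\bar s$ members of $B$ reach level $\bar j$.

**Definition 3.2 (Score).** Let $V$ be a view with at least $m$ finishers, and let $<$ be a linear order on $V$.

- Team $A$ *takes* $(j,s)$ if some initial segment of $(V,<)$ contains at least $s$ level-$j$ marks of $A$ and fewer than $\bar s$ level-$\bar j$ marks of $B$.
- Team $B$ *takes* $(j,s)$ if some initial segment contains at least $\bar s$ level-$\bar j$ marks of $B$ and fewer than $s$ level-$j$ marks of $A$.

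The *score* $\sigma_<(A)$ is the fraction of the $Jm$ cells that $A$ takes.

Exactly one team takes each cell. Both cannot, because initial segments are nested. To see that one does, note that $(s-1)+(\bar s-1)<m$, so $A$ has $s$ finishers or $B$ has $\bar s$ finishers. Thus one of the two counts eventually reaches its target, and a single mark changes only one count.

The definition is unchanged if we exchange $A$ with $B$ and $(j,s)$ with $(\bar j,\bar s)$. Consequently $\sigma_<(B)=1-\sigma_<(A)$.

**Definition 3.3 (Value).** The function `value`$(V,m)$ chooses one admissible order $<$ on $V$. It returns the vector whose coordinate $z$ is
$$\int_0^1\sigma_<(A_\theta)\,d\theta,\qquad\text{where } A_\theta=\{p: x_p(z)>\theta\}$$
and the opposing team $B_\theta$ consists of the other participants.

The score depends only on participants with a mark in $V$, and $V$ shows their inputs. The integrand is a step function. So the value can be computed locally, in time polynomial in $n$ and the size of $V$.

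## 4 Proving Linearizability from Agreement Axioms

This section treats `agree` as a black box. We assume that, in every finite execution in which each process calls it at most once, an instance of `agree` satisfies three *agreement axioms*.

- **(A1)** An item that belongs to every input belongs to every output.
- **(A2)** Every item of an output belongs to some input.
- **(A3)** Any two outputs are comparable under inclusion.

Unlike in lattice agreement, an output need not contain the caller's own input. By applying (A2) to a prefix of the execution, we see that the input in question was supplied before the output was returned.

**Definition 4.1 (Linearizability [15]).** An execution is *linearizable* if its terminated operations, together with some of its pending ones, have a linear order with two properties. First, an operation that terminates before another begins comes before it. Second, each terminated scan returns, for every $q$, the value of the last preceding update of $q$, or the initial value if there is none.

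We identify an operation with the event that it posts at line 1. If operation $e$ has terminated, $O(e)$ denotes the set returned by its call of `join`.

**Lemma 4.1.** *Assume the agreement axioms. For all terminated operations $e$ and $e'$:*

1. *$O(e)$ contains only events posted before $e$ terminates;*
2. *$e\in O(e)$;*
3. *$O(e)$ and $O(e')$ are comparable.*

*Proof.* A call of `join` posts a result with index $h+2$, so the next call by the same process uses larger indices. Each process therefore calls each instance of `agree` at most once, and the axioms apply. Part 1 follows from (A2).

Let $\tau_i$ be the time at which the first result with index $i$ is posted, and let $\tau_0$ be the start of the execution. A collect at line 4 for index $i$ begins after $\tau_{i-1}$. Indeed, if $i=h+1$, then $h=0$ or the process saw a result with index $h$. If $i=h+2$, the process has itself posted a result with index $h+1$. It follows that the times $\tau_i$ increase with $i$, and by (A1) that

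$$\text{every output of }\mathtt{agree}_i\text{ contains all events posted before }\tau_{i-1}.\tag{1}$$

Let $h$ be the number computed by $e$ at line 2. The event $e$ is posted before $\tau_{h+1}$, since otherwise line 2 would have seen a result with index $h+1$. As $O(e)$ is an output of $\mathtt{agree}_{h+2}$, part 2 follows from (1).

For part 3, let $O(e)$ and $O(e')$ have indices $i\le i'$. If $i=i'$, use (A3). Suppose $i<i'$. The collect of $e$ at line 7 begins after $e$ posts its own result with index $i$, so it sees the first result $(i,O^*)$ with that index. By (A3) and the choice of a smallest set, $O(e)\subseteq O^*$. By (A2), all events of $O^*$ are posted before $\tau_i\le\tau_{i'-1}$. Hence $O^*\subseteq O(e')$ by (1). ∎

**Theorem 4.1.** *If `agree` satisfies the agreement axioms, then the snapshot of Figure 2 is linearizable.*

*Proof.* Take the terminated operations, and the pending updates that belong to some set $O(e)$. For a scan $e$, let $\rho(e)=|O(e)|$. For an update $u$, let $\rho(u)$ be the least size of a set $O(e)$ that contains $u$. Such a set exists, by part 2 of Lemma 4.1 if $u$ has terminated. Sort the operations by $\rho$, placing updates before scans in case of a tie and breaking other ties arbitrarily.

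Suppose that $e$ terminates before $e'$ begins. Then $e'\notin O(e)$ by part 1. The set that defines $\rho(e')$ contains $e'$, so by part 3 it strictly contains $O(e)$. Hence $\rho(e')>|O(e)|\ge\rho(e)$, and the order respects real time.

An update $u$ precedes a scan $e$ exactly when $\rho(u)\le|O(e)|$. By part 3, this holds exactly when $u\in O(e)$. The updates of one process appear in the order of their invocation, because the order respects real time. So each scan returns the required values. ∎

## 5 Proving Agreement from Visibility Axioms

It remains to prove the agreement axioms and to count steps. We first analyze one race, then one phase, and finally the whole algorithm.

### 5.1 Stability of Scores

A split of the participants into teams $A$ and $B$ is *$k$-linked* if, for every $k$ members of $A$ and every $k$ members of $B$, one of the former is linked to one of the latter. Put
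$$\eta=\frac1J+\frac{k-1}{m}.$$

**Lemma 5.1 (Stability).** *Let $V$ be a view with at least $m$ finishers, and let the split $(A,B)$ be $k$-linked. Every admissible order $<$ on $V$ satisfies*
$$|\sigma_<(A)-\sigma_\sqsubset(A)|\le\eta .$$

*Proof.* The main step is the following.

*Claim.* Let $(j,s)$ and $(j+1,s+k-1)$ be cells. If $A$ takes $(j+1,s+k-1)$ under $\sqsubset$, then $A$ takes $(j,s)$ under $<$.

Suppose instead that $B$ takes $(j,s)$ under $<$. Note that $\bar j\ge2$, since $j<J$. Definition 3.2 provides two initial segments.

- An initial segment $D$ of $(V,\sqsubset)$ contains at least $s+k-1$ marks of $A$ of level $j+1$, and at most $\bar s-k$ marks of $B$ of level $\bar j-1$.
- An initial segment $D'$ of $(V,<)$ contains at least $\bar s$ marks of $B$ of level $\bar j$, and at most $s-1$ marks of $A$ of level $j$.

Comparing the counts for $A$, we find at least $k$ processes $p\in A$ with
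$$(p,j+1)\in D\quad\text{and}\quad(p,j)\notin D'.$$
Comparing the counts for $B$, we find at least $k$ processes $q\in B$ with
$$(q,\bar j)\in D'\quad\text{and}\quad(q,\bar j-1)\notin D .$$
Some such $p$ and $q$ are linked. All four marks lie in $V$, because $V$ is a view. Since $D$ is an initial segment, $(p,j+1)\sqsubset(q,\bar j-1)$. Axiom (V2) gives $(p,j)\prec(q,\bar j)$, and so $(p,j)<(q,\bar j)$. Since $D'$ is an initial segment, $(p,j)\in D'$. This contradiction proves the claim.

At most $m+(k-1)J$ cells have first coordinate $1$ or second coordinate less than $k$. The claim maps the other cells that $A$ takes under $\sqsubset$ injectively to cells that $A$ takes under $<$. Hence $\sigma_<(A)\ge\sigma_\sqsubset(A)-\eta$. By symmetry the same inequality holds for $B$. As the two scores sum to $1$ under either order, the lemma follows. ∎

We can now compare the values that different processes compute. A view is *ripe* for quota $m$ if it comes from a collect that began when the race already had $m$ finishers.

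**Lemma 5.2.** *Fix a race, a quota $m$ and a coordinate $z$. Suppose that $x_p(z)\in[a,b]\subseteq[0,1]$ for all participants $p$. Suppose also that $(A_\theta,B_\theta)$ is $k$-linked for all $\theta\in[a,b]$ outside a set of measure at most $\zeta$. Then the values computed from ripe views lie in $[a,b]$ in coordinate $z$, and any two of them differ there by at most $2\eta(b-a)+\zeta$.*

*Proof.* If $\theta<a$, then $B_\theta$ is empty and the score of $A_\theta$ is $1$. If $\theta\ge b$, then $A_\theta$ is empty and its score is $0$. So every value lies in $[a,b]$.

Let $U$ be the set of marks posted up to and including the $m$-th mark of level $J$. It is a view with $m$ finishers, and it is an initial segment of $(V,\sqsubset)$ for every ripe view $V$. Under $\sqsubset$, every cell is therefore already taken within $U$. So $\sigma_\sqsubset(A_\theta)$ is the same in all ripe views.

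Now take two ripe views, each with an admissible order. By Lemma 5.1, their scores of $A_\theta$ differ by at most $2\eta$ whenever the split is $k$-linked. They differ by at most $1$ on the exceptional set, and they are equal outside $[a,b]$. Integrating over $\theta$ gives the bound. ∎

### 5.2 Contraction in One Phase

Fix one instance of `phase`. A process is *early* if it executes line 16, and *late* if it executes line 19.

**Lemma 5.3.** *In race 2, every watch list has fewer than $S$ members, and every early participant is linked to every other participant.*

*Proof.* The watch list of an early process is short by the test at line 15. Among the processes that post a flag, consider the last one to finish race 1. Its collect at line 12 shows all of them as finishers, and it shows fewer than $S$ finishers. So fewer than $S$ flags are posted, which bounds the watch lists of late processes.

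Let $p$ and $q$ be early, with $p$ finishing race 1 first. The collect of $q$ at line 14 shows $p$ as a finisher, so $p\in W_q$.

Let $p$ be early and $q$ late. The collect of $p$ at line 14 shows fewer than $S$ finishers, so it began before race 1 had $S$ finishers. The flag of $p$ was posted earlier still. The collect of $q$ at line 18 began after race 1 had $S$ finishers. It therefore sees the flag, and $p\in W_q$. ∎

**Lemma 5.4 (Contraction).** *A call of `phase` takes $O(n)$ steps. If all inputs of the phase lie in $[a,b]\subseteq[0,1]$ in coordinate $z$, then so do all outputs, and any two outputs differ there by at most $6(b-a)/J$.*

*Proof.* Race 1 costs at most $J(r+1)$ steps. Race 2 costs at most $JS$ steps, by Lemma 5.3. The rest consists of at most four collects and one post. The total is $O(n)$.

In race 1 every split is $k_0$-linked, by Lemma 2.1, and the views obtained at line 18 are ripe for quota $S$. Apply Lemma 5.2 with $k=k_0$, $m=S$ and $\zeta=0$. Here $\eta\le2/J$. So the numbers $y(z)$ of the late processes lie in a closed interval $Z\subseteq[a,b]$ of length at most $4(b-a)/J$. Take $Z$ empty if no process is late. Early processes keep their inputs, so all inputs of race 2 lie in $[a,b]$.

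Consider race 2 and a threshold $\theta\notin Z$. All late participants are in the same team. Every pair from opposite teams thus includes an early process, and is linked by Lemma 5.3. So the split is $1$-linked. The views obtained at line 21 are ripe for quota $1$, because the caller has finished the race. Apply Lemma 5.2 with $k=m=1$, $\eta=1/J$ and $\zeta=4(b-a)/J$. The outputs lie in $[a,b]$ and differ by at most $2(b-a)/J+4(b-a)/J$. ∎

### 5.3 Agreement and Step Complexity

**Theorem 5.1.** *Procedure `agree` satisfies the agreement axioms and takes $O(n)$ steps.*

*Proof.* The step bound follows from Lemma 5.4. Let $x_p$ now denote the vector that $p$ holds at line 10, and apply Lemma 5.4 to the eight phases in turn.

If $z$ belongs to every input, then $x_p(z)=1$. If $z$ belongs to no input, then $x_p(z)=0$. Since $0<p/(n+1)<1$, this proves (A1) and (A2).

For every $z$, and all $p,q$ that reach line 10,
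$$|x_p(z)-x_q(z)|\le(6/J)^8\le\frac1{256\,n}<\frac1{n+1}.$$
Let $p<q$, and let $z$ belong to the output of $q$. Then
$$x_p(z)>\frac q{n+1}-\frac1{n+1}\ge\frac p{n+1},$$
so $z$ belongs to the output of $p$. This proves (A3). ∎

**Theorem 5.2.** *Figure 2 is a deterministic, wait-free, linearizable implementation of an $n$-process atomic snapshot from $n$ single-writer registers. Every scan and every update takes $O(n)$ steps, however many operations have been invoked.*

*Proof.* Linearizability follows from Theorems 4.1 and 5.1. An operation performs three posts, four collects and two calls of `agree`. ∎

Both bounds are optimal. A scan that runs alone must read a register of every other process, or it could miss a completed update. For updates, Israeli and Shirazi [18] prove that every wait-free $n$-process snapshot from single-writer registers needs $\Omega(n)$ steps in the worst case.

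In *lattice agreement* [8], processes start with elements of a join-semilattice. They must output pairwise comparable elements, each above the process's own input and below the join of all inputs. In *$\varepsilon$-approximate agreement*, processes start with real numbers. They must output numbers that lie within the range of the inputs and within $\varepsilon$ of each other.

**Corollary 5.1.** *With single-writer registers, the following tasks have deterministic wait-free solutions:*

1. *lattice agreement, in $O(n)$ steps;*
2. *$\varepsilon$-approximate agreement on inputs in $[0,1]$, for $0<\varepsilon<1$, in $O(n+n\log(1/\varepsilon)/\log n)$ steps.*

*Proof.* For part 1, each process calls `join` once with its input, and outputs the join of the values in the returned set. Lemma 4.1 gives the required properties. For part 2, run $\lceil\log(1/\varepsilon)/\log(2n^{1/8})\rceil$ phases on a single coordinate, and apply Lemma 5.4. ∎

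## 6 Related and Future Work

**Snapshots from registers.** The closest earlier result is the $O(n\log n)$ algorithm of Attiya and Rachman [10]. The flag and repeated collect in lines 12–18 are in the spirit of their classifier. Israeli, Shaham and Shirazi [17] make one of the two operations linear, but not both.

Attiya, Herlihy and Rachman [8] reduce snapshots to lattice agreement with linear overhead. Our procedure `join` is a variant of their reduction that works with the weaker axioms (A1)–(A3). The linear algorithm of Inoue et al. [16] needs multi-writer registers. That of Attiya and Fouren [7] needs *dynamic* single-writer registers, whose writer is determined during the execution. Sublinear bounds are possible with multi-writer registers under limited use [4], and with stronger primitives and different interfaces, as reviewed in [20].

**Visibility relations.** Henzinger, Sezgin and Vafeiadis [14] proposed proving linearizability from axioms on relations between events. From Domínguez and Nanevski [11] we take the pairing of observation with separation, and the term *span*. As in their work, the relations are derived from spans, and any linear extension will do. We use none of their theorems as a black box. Their relations are tools of the proof and determine the outcome exactly. Ours are computed by the processes and determine the outcome only approximately, with the error bounded by Lemma 5.1.

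**Approximate agreement.** Weighting inputs by the progress of their owners appears in the work of Attiya, Lynch and Shavit [9]. Schenk [19] and Attiya and Ellen [6] study the step complexity of approximate agreement with multi-writer registers. Rounding approximate agreement to agreement on a simplex, of which line 10 is an instance, is a known technique; see [2] for a recent treatment. Using an expander to coordinate all but a few processes goes back at least to Dwork et al. [13].

**Open questions.** The constant in Theorem 5.2 is large, and we have not tried to optimize it. We do not know whether the same step bound can be reached with bounded registers, or with $O(n)$ words per register. We also do not know whether the bound in part 2 of Corollary 5.1 is tight for very small $\varepsilon$.

## 7 Conclusions

The worst-case step complexity of wait-free atomic snapshots from single-writer registers is $\Theta(n)$, for both scans and updates. The upper bound comes from letting processes compute observation and separation relations between their writes. These relations can be gathered with few reads, and they constrain the order of the writes enough that eight phases of constantly many collects produce comparable outputs.

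## References

[1] Y. Afek, H. Attiya, D. Dolev, E. Gafni, M. Merritt, N. Shavit. Atomic snapshots of shared memory. *J. ACM* 40(4), 1993.

[2] A. Albert, S. Rajsbaum. Solving approximate agreement on continuous and discrete spaces. arXiv:2606.23260, 2026.

[3] J. H. Anderson. Composite registers. *Distributed Computing* 6(3), 1993.

[4] J. Aspnes, H. Attiya, K. Censor-Hillel, F. Ellen. Limited-use atomic snapshots with polylogarithmic step complexity. *J. ACM* 62(1), 2015.

[5] J. Aspnes, M. Herlihy. Wait-free data structures in the asynchronous PRAM model. *SPAA*, 1990.

[6] H. Attiya, F. Ellen. The step complexity of multidimensional approximate agreement. *OPODIS*, 2022.

[7] H. Attiya, A. Fouren. Adaptive and efficient algorithms for lattice agreement and renaming. *SIAM J. Comput.* 31(2), 2001.

[8] H. Attiya, M. Herlihy, O. Rachman. Atomic snapshots using lattice agreement. *Distributed Computing* 8(3), 1995.

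[9] H. Attiya, N. Lynch, N. Shavit. Are wait-free algorithms fast? *J. ACM* 41(4), 1994.

[10] H. Attiya, O. Rachman. Atomic snapshots in O(n log n) operations. *SIAM J. Comput.* 27(2), 1998. Preliminary version in *PODC*, 1993.

[11] J. Domínguez, A. Nanevski. Declarative linearizability proofs for descriptor-based concurrent helping algorithms. arXiv:2307.04653, 2023.

[12] C. Dwork, M. Herlihy, S. Plotkin, O. Waarts. Time-lapse snapshots. *SIAM J. Comput.* 28(5), 1999.

[13] C. Dwork, D. Peleg, N. Pippenger, E. Upfal. Fault tolerance in networks of bounded degree. *SIAM J. Comput.* 17(5), 1988.

[14] T. A. Henzinger, A. Sezgin, V. Vafeiadis. Aspect-oriented linearizability proofs. *CONCUR*, 2013.

[15] M. Herlihy, J. Wing. Linearizability: a correctness condition for concurrent objects. *ACM TOPLAS* 12(3), 1990.

[16] M. Inoue, T. Masuzawa, W. Chen, N. Tokura. Linear-time snapshot using multi-writer multi-reader registers. *WDAG*, 1994.

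[17] A. Israeli, A. Shaham, A. Shirazi. Linear-time snapshot implementations in unbalanced systems. *Mathematical Systems Theory* 28(5), 1995.

[18] A. Israeli, A. Shirazi. The time complexity of updating snapshot memories. *Information Processing Letters* 65(1), 1998.

[19] E. Schenk. Faster approximate agreement with multi-writer registers. *FOCS*, 1995.

[20] N. Sulimany, T. Cory, E. Petrank. Adaptive snapshots require visible reads. arXiv:2608.13705, 2026.

[21] L. A. Vinh. The Szemerédi–Trotter type theorem and the sum-product estimate in finite fields. *European J. Combin.* 32(8), 2011.

## A Proof of the Expansion Property

Lemma 2.1 is a standard point–line incidence bound (see [21]). We include a proof for completeness.

*Proof of Lemma 2.1.* Associate with process $p$ the line $\{(u,w)\in\mathbb F_r^2: w=a_pu-b_p\}$. Distinct processes have distinct lines. For $q\ne p$, we have $q\in N(p)$ exactly when $(a_q,b_q)$ lies on the line of $p$.

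For a point $\xi\in\mathbb F_r^2$, let $d(\xi)$ count the members of $P$ whose lines contain $\xi$. A line has $r$ points, and two distinct lines share at most one point. So
$$\sum_\xi d(\xi)=rk_0,\qquad\sum_\xi d(\xi)^2\le rk_0+k_0(k_0-1).$$
Therefore
$$\sum_\xi\Big(d(\xi)-\frac{k_0}r\Big)^2=\sum_\xi d(\xi)^2-k_0^2\le rk_0 .$$
If the lemma fails, then $d$ vanishes at the $k_0$ points of $P'$. These points contribute $k_0^3/r^2$ to the left side. Hence $k_0^2\le r^3$, contrary to the choice of $k_0$. ∎

## B Bounding the Contents of the Registers

In Figure 2 a register retains its entire history. We show that this is unnecessary. A *word* holds a component value or an integer of $O(\log(nM))$ bits, where $M\ge1$ bounds the number of operations invoked so far.

**Theorem B.1.** *Theorem 5.2 holds with registers of $O(n^2)$ words each.*

*Proof.* We first compress sets and vectors, and then discard old entries.

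*Sets and vectors.* Let each event also record the current value of its owner's component. Call a set of events *closed* if, with each event, it contains the earlier events of the same process. A closed set is represented by its last event from each process, and these events determine the result of a scan. Inputs of `agree` are closed.

Fix an execution of one instance of `agree`. Each call of `value` uses one order for all coordinates, and moving a process from $B$ to $A$ cannot lower the score of $A$. By induction over the races, each computed coordinate $x(z)$ is a monotone function of the set of inputs that contain $z$.

On the events of one process, $x$ is therefore a nonincreasing step function. Its steps occur only at that process's last events in the at most $n$ inputs. We store these events with the steps. In particular, outputs are closed and their last events are available. All coordinates are multiples of $(J^2S)^{-8}$, so they need $O(\log n)$ bits. Thus a vector takes $O(n^2)$ words. The marks and counts of a race take $O(Jr+JS)=O(n)$ words.

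*Old entries.* Call the set returned by `join`, together with its index, an *answer*. We make four changes.

1. At line 1, a process replaces the contents of its register by its new event and its previous answer, if it has one.
2. At line 2, $h$ is the largest index of a result or answer seen.
3. After line 2, a process that reads an answer with index at least $h+2$ immediately returns it as its own answer.
4. Otherwise, a process that reads an answer with index $h+1$ during iteration $h+1$ abandons that iteration and starts iteration $h+2$.

A register now holds one event, one answer, at most two results, and the entries of at most two instances of `agree`. This is $O(n^2)$ words, and the step bound is unchanged.

The answer indices of a process increase. Each is at least the index of every instance that the process has entered so far, and its next operation enters only higher instances. So a register with no answer of index at least $i$ has lost no entry of $\mathtt{agree}_i$ and no result with index $i$. Until it is abandoned, a call of $\mathtt{agree}_i$ therefore reads exactly what it would read without erasure. Regarding abandoned calls as pending, we retain the agreement axioms. Likewise, a process that completes line 7 misses no result with index $h+2$ through erasure.

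A result or answer with index $i$ can be seen only after $\tau_i$. After $\tau_i$, the process that posted the first such result always shows a result or answer with index at least $i$. Hence (1) still holds, and each event is still posted before $\tau_{h+1}$. The proof of Lemma 4.1 thus applies to all sets returned at line 7.

Finally, a set returned under change 3 was earlier returned at line 7 by some operation, and its index is at least $h+2$. It contains the caller's event by (1), and it inherits parts 1 and 3 of Lemma 4.1. The proof of Theorem 4.1 now applies unchanged. ∎
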